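\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ms}[1]{\langle #1\rangle}

\title[Mapping degree sets of simply connected manifolds]
{Maps between simply connected manifolds: Realization of all mapping degree sets from dimension eight on}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55M25, 55P62, 57R65, 03D35}
\keywords{Mapping degrees, realization problem, simply connected manifolds, Massey products, Diophantine sets}

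\begin{document}

\begin{abstract}
We determine which sets of integers are mapping degree sets of closed simply connected manifolds, and the dimensions in which all of them occur.
\begin{itemize}
\item[($\mathcal R$)] For each $n\ge 8$ there is a single simply connected $n$-manifold $N$ such that every recursively enumerable set of integers containing $0$ equals $D(M,N)$ for some simply connected $n$-manifold $M$.
\item[($\mathcal O$)] The bound $8$ is optimal: in dimensions $2\le n\le 7$, not even $\{0,1\}$ is realized with a simply connected target.
\end{itemize}
By a theorem of L\"oh and Uschold, every mapping degree set is recursively enumerable. So the mapping degree set of any pair of closed manifolds is also that of a pair of simply connected $8$-manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unless stated otherwise, manifolds are smooth, closed, connected and oriented. The {\em mapping degree set} of two $n$-manifolds $M$ and $N$ is
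\[
D(M,N):=\{\deg(f)\ |\ f\colon M\to N\}\subseteq\Z,
\]
and $D(N)$ stands for $D(N,N)$. These sets always contain $0$.

Most restrictions on $D(M,N)$ come from the fundamental group, through the simplicial volume, volumes of representations, or the structure of maps between aspherical manifolds. None of these tools applies to a simply connected target. Moreover, the familiar simply connected manifolds have self-maps of degree greater than one, and $D(M,N)$ is closed under multiplication by $D(N)$. It already takes some effort to find a simply connected $N$ with $D(N)$ finite \cite{AL}, \cite{CL}.

We show that simply connected manifolds nevertheless realize every set which is a mapping degree set at all. One target in each dimension $n\geq 8$ is enough.

\subsection{The realization problem}
Neofytidis, Wang and Wang posed the following problem.

\medskip
\noindent{\bf Problem 1.} \cite[Problem 1.1]{NWW} Which sets $A\subseteq\Z$ containing $0$ are of the form $D(M,N)$?
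\medskip

For finite sets, the answer was found by Costoya, Mu\~noz and Viruel in dimension $3$. Neofytidis, Sun, Tian, Wang and Wang extended it to all higher dimensions; the last cases, $n=4,5$, came from their study of maps between circle bundles.

\begin{thmx}\label{t:finite} \cite{CMV}, \cite{NSTWW1}, \cite{NSTWW2}
For each $n\ge3$, every finite set of integers containing $0$ is the mapping degree set of two $n$-manifolds.
\end{thmx}

The manifolds in Theorem \ref{t:finite} are assembled from aspherical pieces. Finite sets are also realized by simply connected manifolds in certain high dimensions \cite[Theorem C and Corollary D]{CMV}. That construction starts from a simply connected $2m$-manifold with a finite set of rational self-mapping degrees, and produces examples of dimension $4m-1$.

For infinite sets there is an obstruction. A set $A\subseteq\Z$ is {\em recursively enumerable} if some algorithm lists its elements.

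\begin{thmx}\label{t:LU} \cite[Proposition A.1]{LU}
Every mapping degree set is recursively enumerable.
\end{thmx}

In the positive direction, Costoya, Mu\~noz, Valverde-Morales and Viruel \cite{CMVV} recently realized the additive submonoids of $\Z$, and the sets obtained from them by finitely many sums and products. They too use aspherical building blocks. See \cite{Ne} for a survey.

\subsection{Simply connected manifolds}
Our main result is the following.

\begin{thm}[Realization Theorem]\label{main}
For each $n\ge 8$ there is a simply connected $n$-manifold $N$ with the following property. For every recursively enumerable set $A\subseteq\Z$ containing $0$, there is a simply connected $n$-manifold $M$ such that
\[
D(M,N)=A.
\]
\end{thm}

The range of dimensions cannot be enlarged, even for finite sets and a varying target. We deduce this from results of Miller, Crowley--Nordstr\"om and Manin.

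\begin{prop}\label{low}
If $N$ is simply connected and $2\le \dim N\le 7$, then for every $M$ the set $D(M,N)$ is either $\{0\}$ or infinite.
\end{prop}

\noindent{\bf Remark 1.} The target in Theorem \ref{main} has to meet two opposing demands. It can have no self-map of degree other than $0$ and $1$, yet a fixed manifold must map to it with every degree. Our $N$ has {\em rational} self-equivalences of degree $\lambda^2$ for all $\lambda\in\Q^\times$. They have both $\lambda$ and $\lambda^{-1}$ as eigenvalues on $H^2$, so they can come from maps only when $\lambda=\pm1$. Their derivative at $\lambda=1$, however, gives a family of maps from another manifold to $N$, whose degree is a non-constant linear function of an integer parameter. Surgery on the source then forces this parameter to be part of a solution of a given Diophantine equation.

\medskip
\noindent{\bf Remark 2.} Several ingredients are borrowed. \v Cadek, Kr\v c\'al, Matou\v sek, Vok\v r\'inek and Wagner \cite{CKMVW} encode quadratic Diophantine equations by attaching cells along Whitehead products; see also \cite{Man2}. They treat the extension problem, in which part of the map is prescribed. Here nothing is prescribed, and all maps of non-zero degree have to be controlled. Fixing a scalar by making it appear with incompatible exponents is the mechanism behind the examples of Arkowitz and Lupton \cite{AL}. The product of five classes in Section \ref{s:massey} is a special case of the pentagonal Massey tensor of Nagy and Nordstr\"om \cite{NN}. The passage to a Poincar\'e duality quotient in Section \ref{s:target} follows Lambrechts and Stanley \cite{LS}.

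\subsection{Applications}
Theorems \ref{t:LU} and \ref{main} answer Problem 1, and show that the answer does not change if the manifolds are required to be simply connected.

\begin{cor}\label{char}
Let $n\ge 8$. For $A\subseteq\Z$, the following are equivalent.
\begin{enumerate}
\item $A$ is the mapping degree set of two manifolds of some dimension.
\item $A$ is the mapping degree set of two simply connected $n$-manifolds.
\item $A$ is recursively enumerable and contains $0$.
\end{enumerate}
\end{cor}

In particular, every arithmetic or geometric progression of integers, together with $0$, is realized by simply connected $8$-manifolds. These are the sets asked about in \cite[Problems 1.6 and 1.8]{NWW}, and they include the arithmetic progressions left open in \cite{CMVV}. We also obtain the following.

\begin{cor}\label{extra}
For each $n\ge 8$ there are simply connected $n$-manifolds $M_1$, $M_2$ and $N$ such that
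\begin{enumerate}
\item $D(N)=\{0,1\}$, while $D(M_1,N)=\Z$;
\item no algorithm decides, given an integer $a$, whether there is a map $M_2\to N$ of degree $a$.
\end{enumerate}
\end{cor}

\section{Two Massey products of different lengths}\label{s:massey}

We fix $n\ge 8$ until the end of Section \ref{s:source}, and put $\ell=\lceil n/2\rceil$. In this section we define two operations which turn classes of degree $2$ into a class of degree $n$. One has $\ell$ arguments and the other has $\ell+1$.

Cohomology has rational coefficients unless others are shown. A {\em cdga} is a commutative differential graded algebra over $\Q$. A {\em model} of a space is a cdga joined by quasi-isomorphisms to its algebra of polynomial forms. We refer to \cite{FHT} for rational homotopy theory.

For $k\in\{0,3,5,6\}$ and $m\ge0$, let $\Lambda$ be the Sullivan algebra generated by cocycles $x_1,\dots,x_{k+m}$ of degree $2$, and by the elements $z_i$ of degree $3$ and $w_i$ of degree $4$ listed in the table below. Their differentials are
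\[
dz_i=x_ix_{i+1},\qquad dw_i=x_iz_{i+1}-z_ix_{i+2}.
\]
In these formulas and in the table, indices lie in $\{1,\dots,k\}$ and are read modulo $k$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
k&\text{further generators}&\omega_k&\text{degree of }\omega_k\\ \hline
0&\text{none}&1&0\\
3&z_1,z_2&x_1z_2-z_1x_3&5\\
5&z_1,\dots,z_5&\sum_{i=1}^5x_iz_{i+1}z_{i+3}&8\\
6&z_1,\dots,z_6,\ w_1,\dots,w_6&z_1z_3z_5-z_2z_4z_6-\sum_{i=1,3,5}w_i\,dw_{i+3}&9
\end{array}
\]

\begin{lem}
Each $\omega_k$ is a cocycle.
\end{lem}

\begin{proof}
This is clear for $k=0,3$. For $k=5$, put $b_i=x_ix_{i+1}x_{i+2}z_{i+3}$. Then $d(x_iz_{i+1}z_{i+3})=b_i-b_{i+3}$, and the sum over $i$ vanishes. For $k=6$, put $a_i=x_ix_{i+3}z_{i+1}z_{i+4}$. Expanding the product gives
\[
dw_i\,dw_{i+3}=a_i-a_{i+2}+(dz_{i+2})z_{i+4}z_i-(dz_{i+5})z_{i+1}z_{i+3}.
\]
The sum over $i=1,3,5$ is $d(z_1z_3z_5)-d(z_2z_4z_6)$.
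\end{proof}

Put $\omega=\omega_k\,x_{k+1}\cdots x_{k+m}$. We call $(\Lambda,\omega)$ a {\em pattern} of {\em length} $k+m$. We use only the two patterns given by the following values of $(k,m)$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c}
&(\Lambda',\omega')&(\Lambda'',\omega'')\\ \hline
n\text{ even}&(0,\,n/2)&(5,\,(n-8)/2)\\
n\text{ odd}&(3,\,(n-5)/2)&(6,\,(n-9)/2)
\end{array}
\]
Both $\omega'$ and $\omega''$ have degree $n$, and the lengths are $\ell$ and $\ell+1$ respectively. All generators of $\Lambda'$ and $\Lambda''$ have degree at most $n-5$.

Let $(\Lambda,\omega)$ be one of these two patterns, and let $\cA$ be a cdga with $H^3(\cA)=0$. A tuple $\by=(y_1,\dots,y_{k+m})$ in $H^2(\cA)$ is {\em admissible} if there is a morphism $\varphi\colon\Lambda\to\cA$ with $[\varphi(x_i)]=y_i$ for all $i$. We then put
\[
\ms{\by}:=[\varphi(\omega)]\in H^n(\cA).
\]
The length of $\by$ shows which pattern is meant. Linear maps are applied to tuples entry by entry.

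\begin{lem}\label{massey}
Let $h\colon\cA\to\cA_1$ be a morphism of cdgas with $H^3(\cA)=H^3(\cA_1)=0$, and let $\by$ be a tuple in $H^2(\cA)$.
\begin{enumerate}
\item If $\by$ is admissible, then $\ms{\by}$ does not depend on $\varphi$.
\item If $\by$ is admissible, so is $h^*\by$, and $\ms{h^*\by}=h^*\ms{\by}$.
\item Suppose that $h^*$ is bijective in degrees $\le n-5$ and injective in degree $n-4$. If $h^*\by$ is admissible, so is $\by$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\varphi$ and $\psi$ be two choices. We use the homotopy extension property for the inclusions in $\Lambda$ of the Sullivan subalgebras generated by the $x_i$, and by the $x_i$ and $z_i$. As $\varphi(x_i)$ and $\psi(x_i)$ are cohomologous, we may change $\psi$ by a homotopy so that they are equal. Then $\psi(z_i)-\varphi(z_i)$ is a cocycle of degree $3$, hence exact. After a second homotopy, $\psi$ and $\varphi$ agree on all $x_i$ and $z_i$. This finishes the proof unless $k=6$. In that case $c_i=\psi(w_i)-\varphi(w_i)$ is a cocycle, and
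\[
\psi(\omega_6)-\varphi(\omega_6)=-d\Big(\sum_{i=1,3,5}c_i\,\varphi(w_{i+3})\Big).
\]

(2) Use $h\circ\varphi$.

(3) The obstructions to lifting a morphism $\Lambda\to\cA_1$ through $h$ up to homotopy, one generator at a time, lie in the relative cohomology $H^{j+1}(h)$, where $j\le n-5$ is the degree of the generator. By assumption $H^i(h)=0$ for $i\le n-4$. So a lift exists, and it represents $\by$ since $h^*$ is injective on $H^2$.
\end{proof}

Consequently, admissibility and $\ms{\by}$ are defined for spaces with $H^3=0$. They are natural for maps between such spaces, and they can be computed in any model. The zero tuple is admissible, with product $0$.

\section{The target manifold}\label{s:target}

The aim of this section is to construct $N$. We use the following case of the realization theorem of Barge and Sullivan, in which all Pontryagin classes are taken to be zero.

\begin{thmx}\label{t:BS} \cite{Ba}, \cite[Theorem 13.2]{Su}
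Let $B$ be a cdga of finite type with $B^0=\Q$ and $B^1=0$, whose cohomology satisfies Poincar\'e duality in dimension $n\ge5$. If $4$ divides $n$, assume that the intersection form on $H^{n/2}(B)$ is hyperbolic. Then $B$ is a model of a simply connected $n$-manifold.
\end{thmx}

The next proposition lists all the properties of $N$ that will be needed.

\begin{prop}\label{target}
There is a simply connected $n$-manifold $N$ with a finite-dimensional model $B$, where $B^0=\Q$ and $B^1=0$, such that the following hold. Put $V=H^2(N)$, and let $R\subseteq\Sym^2V$ be the kernel of the cup product $\Sym^2V\to H^4(N)$.
\begin{enumerate}
\item $H^3(N)=0$.
\item $B$ has a derivation $\theta$ of degree $0$ which commutes with $d$ and acts on $H^n(B)$ as multiplication by $2$.
\item There is a $2$-dimensional subspace $K\subseteq V$ with $K\cdot V\subseteq R$.
\item There are admissible tuples $\bx'$ and $\bx''$ in $V$, of lengths $\ell$ and $\ell+1$, with $\ms{\bx'}\neq0$ and $\ms{\bx''}\ne0$.
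\item Suppose $T\in\GL(V)$ and $(\Sym^2T)(R)\subseteq R$. Then there are $\lambda,t\in\Q^\times$ such that $\lambda$, $t$ and $t^2/\lambda$ are eigenvalues of $T$, the tuples $T\bx'$ and $T\bx''$ are admissible, and
\[
\ms{T\bx'}=\lambda^2t^{\ell-2}\ms{\bx'},\qquad \ms{T\bx''}=\lambda^2t^{\ell-1}\ms{\bx''}.
\]
\end{enumerate}
\end{prop}

We first choose the quadratic relations. Let $\cX$ be the set of the $2\ell+1$ generators of degree $2$ of $\Lambda'\otimes\Lambda''$. Give {\em weight} $1$ to two of those in $\Lambda'$ and to two of those in $\Lambda''$, and weight $0$ to the rest. Fix $p\in\cX$ of weight $1$ and $q\in\cX$ of weight $0$. Let $v$ be a new symbol of weight $-1$.

Enumerate $\cX\cup\{v\}$ as $e_1,\dots,e_r$, and let $V_0$ be the vector space with this basis. For $1\le i\le r$, let $L_i$ be a vector space of dimension $i(r+1)$ and weight $0$, with a fixed basis. Put
\[
L=L_1\oplus\dots\oplus L_r,\qquad V_1=V_0\oplus L.
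\]
Let $R_1\subseteq\Sym^2V_1$ be spanned by the following elements, each of which is homogeneous for the weight:
\begin{itemize}
\item[(a)] the monomials $dz$, where $z$ is a generator of degree $3$ of $\Lambda'$ or $\Lambda''$;
\item[(b)] $v(x-p)$ for $x\in\cX$ of weight $1$, \ $v(x-q)$ for $x\in\cX$ of weight $0$, \ and $vp-q^2$;
\item[(c)] the monomials $e_iy$, where $1\le i\le r$ and $y$ is a basis vector of $L_i$.
\end{itemize}

\begin{lem}\label{rigid}
No non-zero $y\in V_1$ satisfies $yV_1\subseteq R_1$. If $T\in\GL(V_1)$ and $(\Sym^2T)(R_1)\subseteq R_1$, then there are $\lambda,t\in\Q^\times$ such that
\[
Tx=\lambda x\ \ (x\in\cX\text{ of weight }1),\qquad Tx=tx\ \ (x\in\cX\text{ of weight }0),\qquad Tv=(t^2/\lambda)v.
\]
\end{lem}

\begin{proof}
For $y\ne0$, let $a(y)$ be the dimension of $\{y'\in V_1\ |\ yy'\in R_1\}$. Write $y=y_0+y_L$ and $y'=y_0'+y_L'$ according to $V_1=V_0\oplus L$, and suppose $yy'\in R_1$. Then
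\[
y_Ly_L'=0\qquad\text{and}\qquad y_0y_L'+y_0'y_L\in\bigoplus_ie_iL_i .
\]
If $y_L\ne0$, the first condition gives $y_L'=0$. If $y_L=0$, the second shows that $y'_L\in L_i$ for every $i$ such that $e_i$ occurs in $y_0$. Hence $a(y)\le r$ unless $y$ is a multiple of some $e_i$, while
\[
i(r+1)\le a(e_i)\le i(r+1)+r.
\]
In all cases $a(y)<\dim V_1$, which is the first assertion.

Since $\Sym^2T$ is injective, it maps $R_1$ onto $R_1$. So $a(Ty)=a(y)$. The ranges above are pairwise disjoint, and therefore each $e\in\cX\cup\{v\}$ is an eigenvector, say $Te=t_ee$.

Let $\gamma$ be the linear form on $\Sym^2V_1$ which is $1$ on the monomials $q^2$ and $vx$ for $x\in\cX$, and $0$ on all other monomials. It vanishes on $R_1$. Applying $\gamma$ to the images of the elements (b) gives $t_x=t_p$ for $x$ of weight $1$, $t_x=t_q$ for $x$ of weight $0$, and $t_vt_p=t_q^2$. Take $\lambda=t_p$ and $t=t_q$.
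\end{proof}

\begin{proof}[Proof of Proposition \ref{target}]
By a {\em weight grading} of a cdga we mean a second grading, by $\Z$, which is additive on products and preserved by $d$.

\smallskip
\noindent{\bf Step I.} {\em A Sullivan algebra with a linear form in degree $n$.}
The monomials (a) are distinct. Complete them to a basis of $R_1$ by elements from (b) and (c). Let $F$ be the Sullivan algebra obtained from $\Lambda'\otimes\Lambda''$ by adjoining $v$ and the basis of $L$ as cocycles of degree $2$, and, for each added basis element of $R_1$, a generator of degree $3$ having it as differential. Then $F^1=0$, $F^2=V_1$, and $d$ maps $F^3$ isomorphically onto $R_1\subseteq F^4$. The weights on $V_1$ extend uniquely to a weight grading of $F$.

In the cocycle $\omega$ of a pattern, single out the monomial which is the product of $x_{k+1}\cdots x_{k+m}$ with
\[
1,\qquad x_1z_2,\qquad x_5z_1z_3,\qquad z_1z_3z_5\qquad\text{for }k=0,\ 3,\ 5,\ 6\text{ respectively.}
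\]
This gives a monomial $\mu'$ of $\omega'$ and a monomial $\mu''$ of $\omega''$, both of weight $2$. Let $\alpha\colon F^n\to\Q$ be the sum of the coefficients of $\mu'$ and $\mu''$. Then $\alpha(\omega')=\alpha(\omega'')=1$, and $\alpha$ vanishes in weights other than $2$.

We claim that $\alpha\circ d=0$. It is enough to see that no monomial in the differential of a generator divides $\mu'$ or $\mu''$. Such a monomial is of one of four kinds. It is a product of two of the variables $x_1,\dots,x_k$ of one pattern; or it contains one of the variables $x_1,\dots,x_6$ of a pattern with $k=6$; or it contains $v$ or a basis vector of $L$; or it is $q^2$. In each case the claim is clear.

\smallskip
\noindent{\bf Step II.} {\em Achieving Poincar\'e duality.}
Let $J$ be the graded dual of the differential $F$-module $F/F^{\ge5}$, shifted so that $J^{n-i}=(F^i)^*$ for $0\le i\le4$. Let $o\in J^n$ be dual to $1$. Thus $a\phi=\pm\phi(a)\,o$ for $a\in F^i$ and $\phi\in J^{n-i}$. Let $C=F\oplus J$ be the cdga in which $J\cdot J=0$. It has a weight grading, where the dual of the part of weight $j$ of $F^i$ has weight $2-j$.

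Define $\varepsilon\colon C\to\Q$ by $\varepsilon(a+so)=\alpha(a)+s$ in degree $n$, and by zero in other degrees. Since $J^{n-1}=0$, we have $\varepsilon\circ d=0$. Also, $\varepsilon$ vanishes in weights other than $2$. Hence
\[
I=\{c\in C\ |\ \varepsilon(cc')=0\text{ for all }c'\in C\}
\]
is a differential ideal, homogeneous for both gradings. Put $B_1=C/I$. This is a finite-dimensional cdga with a weight grading. The pairing $\varepsilon(bb')$ identifies $B_1$, as a complex, with its shifted dual. So $H^*(B_1)$ satisfies Poincar\'e duality, and $H^n(B_1)$ is spanned by $[o]$, which has weight $2$.

For $i\le4$ the map $F^i\to B_1^i$ is injective, because $F^i$ pairs perfectly with $J^{n-i}$. For $i\le3$ it is bijective, because $J$ lies in degrees $\ge n-4\ge4$. Therefore $B_1^0=\Q$, $B_1^1=0$, $H^2(B_1)=V_1$ and $H^3(B_1)=0$, and the kernel of $\Sym^2V_1\to H^4(B_1)$ is $R_1$. Both $\omega'$ and $\omega''$ map to $o$ in $B_1$.

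\smallskip
\noindent{\bf Step III.} {\em The manifold.}
Let $K$ be a $2$-dimensional space in degree $2$ and weight $0$, and put its dual $K^*$ in degree $n-2$ and weight $2$. If $4$ divides $n$, let $U_0$ be a copy of $H^{n/2}(B_1)$, with its degree and weights, and with the negative of its intersection form. Otherwise let $U_0=0$. Then $U=K\oplus K^*\oplus U_0$ carries a non-degenerate graded symmetric pairing $(\ ,\ )$ of degree $n$ and weight $2$. Define $B=B_1\oplus U$ by
\[
dU=0,\qquad U\cdot B_1^{>0}=0,\qquad uu'=(u,u')\,o\quad(u,u'\in U).
\]
This is a cdga with a weight grading and with Poincar\'e duality. If $4$ divides $n$, its intersection form is the sum of a form and its negative, so it is hyperbolic. By Theorem \ref{t:BS}, $B$ is a model of a simply connected $n$-manifold $N$.

We have $H^3(N)=0$, $V=V_1\oplus K$ and $R=R_1\oplus K\cdot V$. This gives (1) and (3). For (2), let $\theta$ multiply each homogeneous element by its weight. For (4), let $\bx'$ and $\bx''$ be the tuples of generators of degree $2$ of $\Lambda'$ and $\Lambda''$. Then $\ms{\bx'}=\ms{\bx''}=[o]\neq 0$.

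\smallskip
\noindent{\bf Step IV.} {\em Proof of} (5).
By the first part of Lemma \ref{rigid}, $K=\{y\in V\ |\ yV\subseteq R\}$. So $T$ preserves $K$, and it induces an automorphism of $V/K=V_1$ preserving $R_1$. Let $\lambda$ and $t$ be given by Lemma \ref{rigid}. Then $\lambda$, $t$ and $t^2/\lambda$ are eigenvalues of $T$.

Let $(\Lambda,\omega)$ be either pattern, and write $Tx_i=t_ix_i+y_i$ with $y_i\in K$. Two of the $t_i$ equal $\lambda$ and the others equal $t$. Since $K$ annihilates $B_1^{>0}\oplus K$, the formulas
\[
x_i\mapsto t_ix_i+y_i,\qquad z_i\mapsto t_it_{i+1}z_i,\qquad w_i\mapsto t_it_{i+1}t_{i+2}w_i
\]
define a morphism $\Lambda\to B$. For the same reason, the $y_i$ do not contribute to the image of $\omega$. Every monomial of $\omega$ is multiplied by $t_1\cdots t_{k+m}$, and (5) follows.
\end{proof}

\section{A linear family of maps: from a derivation to topology}\label{s:family}

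In this section we use the derivation $\theta$ to produce maps of unbounded degree from a fixed manifold to $N$. The passage from rational maps to genuine ones rests on the theorem of Sullivan and Wilkerson.

\begin{thmx}\label{t:SW} \cite[Theorems 6.1 and 10.3]{Su}, \cite{Wi}
Let $X$ be a simply connected finite complex. The homotopy classes of self-equivalences of its rationalization $X_\Q$ are the rational points of a linear algebraic group over $\Q$, which acts algebraically on $H^*(X)$ with unipotent kernel. The classes induced by self-equivalences of $X$ form an arithmetic subgroup.
\end{thmx}

\begin{prop}\label{family}
There are a simply connected $n$-manifold $P$ with $H^3(P)=0$, an integer $c\ge1$, and linear maps $\varphi_0,\varphi_1\colon V\to H^2(P)$ with the following properties.
\begin{enumerate}
\item For each $j\in\Z$ there is a map $f_j\colon P\to N$ of degree $cj$ which induces $\varphi_0+j\varphi_1$ on $H^2$.
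\item For each $j\in\Q$ and each admissible tuple $\by$ in $V$, the tuple $(\varphi_0+j\varphi_1)\by$ is admissible, and
\[
\ms{(\varphi_0+j\varphi_1)\by}[P]=cj\cdot\ms{\by}[N].
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tau$ be a symbol of degree $0$ with $\tau^2=0$ and $d\tau=0$. Consider the cdga
\[
\widetilde B=B\oplus\tau B^{>0}\subseteq B\otimes\Q[\tau]/(\tau^2),
\]
and the inclusion $\iota\colon B\to\widetilde B$. We have $\widetilde B^0=\Q$, $\widetilde B^1=0$ and $H^3(\widetilde B)=0$. As $\theta$ is a derivation commuting with $d$, the maps
\[
\gamma_j(b+\tau b')=b+\tau(b'+j\,\theta b),\qquad j\in\Q,
\]
are automorphisms of $\widetilde B$, and $\gamma_j\gamma_{j'}=\gamma_{j+j'}$.

\smallskip
\noindent{\bf Step I.} {\em Realizing $\iota$.}
We find a simply connected finite complex $X$ with model $\widetilde B$, and a map $\pi\colon X\to N$ with $\pi^*=\iota^*$ in cohomology.

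The morphism $\iota$ is realized by a map $X_0\to N_\Q$ of simply connected rational spaces. Let $X_1$ be the universal cover of the homotopy pullback of $X_0\to N_\Q\leftarrow N$. The homotopy fiber of $N\to N_\Q$ is connected and has torsion homotopy groups, so $X_1\to X_0$ is a rational equivalence. In particular $H_*(X_1;\Q)$ has finite total dimension.

Start with a finite wedge $X$ of $2$-spheres and a map $X\to X_1$ which is bijective on $H_2(-;\Q)$. By the relative Hurewicz theorem over $\Q$, the first non-zero group $H_i(X_1,X;\Q)$ has a basis coming from $\pi_i(X_1,X)$. Attaching the corresponding $i$-cells to $X$ kills this group and leaves the other relative groups unchanged. After finitely many steps $X\to X_1$ is a rational equivalence. Let $\pi$ be the composite $X\to X_1\to N$.

\smallskip
\noindent{\bf Step II.} {\em Realizing a power of $\gamma_1$.}
The automorphism $\gamma_1$ defines a self-equivalence of $X_\Q$ which acts unipotently on cohomology. So it is a unipotent element of the algebraic group in Theorem \ref{t:SW}. A unipotent rational matrix has a power with integer entries, and hence a unipotent rational element has a power in any given arithmetic subgroup. Thus there are $m\ge1$ and a homotopy equivalence $h\colon X\to X$ with $h^*=\gamma_m^*$.

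\smallskip
\noindent{\bf Step III.} {\em Passing to a manifold.}
We have $H^n(X)=H^n(N)\oplus\tau H^n(N)$. Let $\beta\in H_n(X;\Q)$ be the class on which $a+\tau a'$ takes the value $a'[N]$. Since stable homotopy and homology agree rationally \cite{Se}, there are an integer $k\ge1$ and a map $\psi\colon P\to X$ from a stably framed $n$-manifold with $\psi_*[P]=k\beta$. As $n\ge8$, framed surgery below the middle dimension \cite[Theorem 1.2]{Wa} makes $\psi$ a $4$-connected map without changing $\psi_*[P]$. Then $P$ is simply connected and $H^3(P)=0$.

By Proposition \ref{target} (2), for $a\in H^n(N)$ and $j\in\Q$ we have $\gamma_{mj}^*\iota^*a=a+2mj\,\tau a$. Therefore
\begin{equation}\label{e:deg}
(\psi^*\gamma_{mj}^*\iota^*a)[P]=cj\cdot a[N],\qquad\text{where } c=2mk.
\end{equation}
On $V$, the map $\psi^*\gamma_{mj}^*\iota^*$ equals $\varphi_0+j\varphi_1$, where $\varphi_0(y)=\psi^*(y)$ and $\varphi_1(y)=m\,\psi^*(\tau\,\theta y)$. So (1) holds for $f_j=\pi\circ h^j\circ\psi$. Statement (2) follows from \eqref{e:deg} and Lemma \ref{massey}, applied to the morphism $\gamma_{mj}\circ\iota$ and to the map $\psi$.
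\end{proof}

\section{The source manifolds}\label{s:source}

We now prove Theorem \ref{main}, for the manifold $N$ of Proposition \ref{target}. Fix a recursively enumerable set $A\subseteq\Z$ containing $0$. It enters the proof through the theorem of Davis, Putnam, Robinson and Matiyasevich.

\begin{thmx}\label{t:DPRM} \cite{Mat}
If $A\subseteq\Z$ is recursively enumerable, there is a polynomial $G_0$ with integer coefficients such that an integer $a$ lies in $A$ if and only if $G_0(a,b_1,\dots,b_m)=0$ for some integers $b_1,\dots,b_m$.
\end{thmx}

\subsection{The equation}
Let $c$ be as in Proposition \ref{family}, and put $s=c+m$. For $u=(u_1,\dots,u_s)$, define
\[
\delta(u)=cu_1+u_2+\dots+u_c,\qquad
G(u)=G_0\big(\delta(u),u_{c+1},\dots,u_s\big)^2+\sum_{i=2}^c(u_i^2-u_i)^2 .
\]
Every rational zero of $G$ has $u_2,\dots,u_c\in\{0,1\}$. Let $\Sigma\subseteq\Z^s$ be the set of integer zeros of $G$. Division with remainder by $c$ shows that
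\begin{equation}\label{e:A}
\delta(\Sigma)=A.
\end{equation}

Choose an integer $\kappa\ge2$ which is at least the degree of $G$. Let $\cM$ be the set of monomials of degree $\le\kappa$ in $u_1,\dots,u_s$. The coordinates of a vector $\xi\in\Q^{\cM}$ are written $\xi_\mu$ for $\mu\in\cM$; in particular $\xi_1$ is the coordinate of the constant monomial. For $u\in\Q^s$, put $\nu(u)=(\mu(u))_{\mu\in\cM}$. Define
\[
E=\operatorname{span}\{\nu(u)\ |\ u\in\Sigma\}\subseteq\Q^{\cM},\qquad
E_2=\operatorname{span}\{\nu(u)^2\ |\ u\in\Sigma\}\subseteq\Sym^2E.
\]

\begin{lem}\label{veronese}\
\begin{enumerate}
\item Suppose $\xi\in E$ and $\xi^2\in E_2$. Then either $\xi_\mu=0$ for all $\mu$ of degree $\le1$, or $\xi$ is a non-zero multiple of $\nu(u)$ for some $u\in\Q^s$ with $G(u)=0$.
\item There is no $2$-dimensional subspace of $E$ all of whose elements $\xi$ satisfy $\xi^2\in E_2$.
\end{enumerate}
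\end{lem}

\begin{proof}
If $\xi^2\in E_2$, then every quadratic form which vanishes on $\nu(\Sigma)$ vanishes at $\xi$. In particular $\xi_{\mu_1}\xi_{\mu_2}=\xi_{\mu_3}\xi_{\mu_4}$ whenever $\mu_1\mu_2=\mu_3\mu_4$. These equations define the image of the Veronese embedding of degree $\kappa$ of the projective space $\mathbb P^s$. This variety contains no line, as $\kappa\ge2$. That proves (2).

For (1) we may assume $\xi\ne0$. Then $[\xi]$ is the image of a rational point $[u_0:u_1:\dots:u_s]$. If $u_0=0$, then $\xi_\mu=0$ for all $\mu$ of degree less than $\kappa$. Otherwise we may take $u_0=1$, and $\xi$ is a non-zero multiple of $\nu(u)$. The coefficients of $G$ define a linear form on $\Q^{\cM}$ which takes the value $G(u)$ at $\nu(u)$. It vanishes on $E$, so $G(u)=0$.
\end{proof}

Let $\widehat R\subseteq\Sym^2(V\otimes E)$ be the sum, over $u\in\Sigma$, of the images of $R$ under the symmetric squares of the maps $V\to V\otimes E$, $y\mapsto y\otimes\nu(u)$. The next lemma will describe all maps of non-zero degree on the level of $H^2$.

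\begin{lem}\label{tensor}
Let $\rho\colon V\to V\otimes E$ be an injective linear map with $(\Sym^2\rho)(R)\subseteq\widehat R$. Then $\rho(y)=Ty\otimes\xi$ for some $\xi\in E$ and $T\in\GL(V)$ which satisfy $\xi^2\in E_2$ and $(\Sym^2T)(R)\subseteq R$.
\end{lem}

\begin{proof}
Consider the linear maps from $\Sym^2(V\otimes E)$ to $\Sym^2V\otimes\Sym^2E$ and to $\bigwedge^2V\otimes\bigwedge^2E$ given by
\[
\pi_+\big((y\otimes\xi)(y'\otimes\xi')\big)=yy'\otimes\xi\xi',\qquad
\pi_-\big((y\otimes\xi)(y'\otimes\xi')\big)=(y\wedge y')\otimes(\xi\wedge\xi').
\]
By the definition of $\widehat R$,
\begin{equation}\label{e:proj}
\pi_+(\widehat R)\subseteq R\otimes E_2,\qquad\pi_-(\widehat R)=0.
\end{equation}

Let $K$ be as in Proposition \ref{target} (3). For $\sigma\in\rho(K)$ we have $\sigma^2\in\widehat R$, so $\pi_-(\sigma^2)=0$. This says that all $2\times2$ minors of $\sigma$ vanish. Thus every non-zero $\sigma\in\rho(K)$ has the form $y\otimes\eta$, and then $\eta^2\in E_2$ by the first part of \eqref{e:proj}.

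A plane of tensors of rank at most one has the form $y\otimes E'$ or $V'\otimes\xi$, where $E'\subseteq E$ or $V'\subseteq V$ is a plane. Lemma \ref{veronese} (2) excludes the first form. So $\rho(K)=V'\otimes\xi$ with $\xi\neq 0$ and $\xi^2\in E_2$.

Extend $\xi$ to a basis $\xi,\eta_1,\eta_2,\dots$ of $E$. For $y\in V$, write $\rho(y)=Ty\otimes\xi+\sum_iy_i\otimes\eta_i$. Since $Ky\subseteq R$, for each $y'\in V'$ we get
\[
0=\pi_-\big((y'\otimes\xi)\,\rho(y)\big)=\sum_i(y'\wedge y_i)\otimes(\xi\wedge\eta_i).
\]
Hence $y'\wedge y_i=0$ for all $y'$ in the plane $V'$, and so $y_i=0$. Thus $\rho(y)=Ty\otimes\xi$, and $T$ is invertible because $\rho$ is injective. Finally, $\pi_+$ maps $(\Sym^2\rho)(R)$ onto $(\Sym^2T)(R)\otimes\xi^2$. By \eqref{e:proj}, $(\Sym^2T)(R)\subseteq R$.
\end{proof}

\subsection{The cobordism}
Let $N_2,\dots,N_c$ be copies of $N$, and consider the disjoint union
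\[
Y=P\sqcup N_2\sqcup\dots\sqcup N_c.
\]
Call a rational cohomology class {\em integral} if it comes from integer cohomology, and let $V_\Z\subseteq V$ be the lattice of integral classes.

\begin{prop}\label{cobordism}
There are a simply connected oriented cobordism $W$ from $Y$ to a simply connected $n$-manifold $M$, and an identification $H^2(W)=V\otimes E$, with the following properties.
\begin{enumerate}
\item The pair $(W,M)$ is $(n-4)$-connected, and $H^3(W)=0$.
\item The class $y\otimes\xi$ restricts to $\xi_1\varphi_0(y)+\xi_{u_1}\varphi_1(y)$ on $P$, and to $\xi_{u_i}y$ on $N_i$.
\item If $y\otimes\xi$ is integral, then $\xi_\mu y\in V_\Z$ for all $\mu\in\cM$.
\item The kernel of the cup product $\Sym^2H^2(W)\to H^4(W)$ is $\widehat R$.
\item For each $u\in\Sigma$ there is a map $M\to N$ of degree $\delta(u)$.
\end{enumerate}
\end{prop}

\begin{proof}
We attach handles of indices $1$, $2$, $3$ and $4$ to the upper end of $Y\times[0,1]$. At every stage, the cobordism is obtained from a collar of its upper boundary by attaching handles of index at least $n-3$. So the inclusion of the upper boundary is $(n-4)$-connected, and in particular $4$-connected.

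It follows that, once the cobordism is simply connected, finitely many elements of its $\pi_2$ or $\pi_3$ can be represented by disjoint embedded spheres in the upper boundary, since $n>6$. Every $3$-sphere has trivial normal bundle, and so does every $2$-sphere whose class is divisible by $2$. We can therefore attach handles along such classes.

\smallskip
\noindent{\bf Step I.} {\em Handles of indices $1$ and $2$.}
Choose $\sigma_1,\dots,\sigma_b\in\pi_2(N)=H_2(N;\Z)$ which form a basis modulo torsion. Thus $y\in V_\Z$ if and only if $y(\sigma_i)\in\Z$ for all $i$. Join the components of $Y\times[0,1]$ by $c-1$ oriented $1$-handles. Then attach a trivial $2$-handle for each pair $(i,\mu)$, where $1\le i\le b$ and $\mu\in\cM$. The result is
\[
W_1\simeq P\vee N_2\vee\dots\vee N_c\vee\bigvee_{i,\mu}S^2_{i,\mu}.
\]
It is simply connected, and $H^3(W_1)=0$.

For $u\in\Sigma$, define $g_u\colon W_1\to N$ on the wedge summands as follows. On $P$ it is the map $f_{u_1}$ of Proposition \ref{family}, homotoped to preserve base points. On $N_i$ it is the identity if $u_i=1$, and constant if $u_i=0$. On $S^2_{i,\mu}$ it represents $\mu(u)\sigma_i$. Then
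\begin{equation}\label{e:gu}
(g_u)_*[Y]=\delta(u)[N].
\end{equation}

Define a linear map $V\otimes E\to H^2(W_1)$ by sending $y\otimes\xi$ to the class which has the restrictions in (2), and takes the value $\xi_\mu\,y(\sigma_i)$ on $S^2_{i,\mu}$. The values on the spheres show that this map is injective, and we regard it as an inclusion. By construction,
\begin{equation}\label{e:guH}
g_u^*(y)=y\otimes\nu(u)\qquad(y\in V,\ u\in\Sigma).
\end{equation}
These classes span $V\otimes E$.

\smallskip
\noindent{\bf Step II.} {\em Handles of index $3$.}
By \eqref{e:guH}, the common kernel of the maps $(g_u)_*$ on $\pi_2(W_1)\otimes\Q=H_2(W_1;\Q)$ is the annihilator of $V\otimes E$. Choose elements of $\pi_2(W_1)$ which form a basis of this kernel. Multiply them by twice the order of the torsion subgroup of $\pi_2(N)$. Then each $(g_u)_*$ sends them to $0$ in $\pi_2(N)$.

Attach $3$-handles along these classes, and call the result $W_2$. Each $g_u$ extends over $W_2$; we fix an extension and keep its name. The attaching classes are linearly independent in $H_2(W_1;\Q)$, so $H^3(W_2)=0$. Restriction to $W_1$ identifies $H^2(W_2)$ with $V\otimes E$.

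\smallskip
\noindent{\bf Step III.} {\em Handles of index $4$.}
The groups $\pi_3(W_2)$ and $\pi_3(N)$ are finitely generated. Choose elements of $\pi_3(W_2)$ which form a basis of the common kernel of the maps $(g_u)_*$ on $\pi_3(W_2)\otimes\Q$. Multiply them by the order of the torsion subgroup of $\pi_3(N)$, and attach $4$-handles along them. Let $W$ be the result, and let $M$ be its upper boundary, oriented so that $[M]=[Y]$ in $H_n(W;\Z)$. Again each $g_u$ extends over $W$.

We have $H^2(W)=H^2(W_2)=V\otimes E$, and $H^3(W)$ injects into $H^3(W_2)=0$. So (1) holds, and $M$ is connected and simply connected because $W$ is. Statement (2) holds by definition, and (3) follows by evaluating on the spheres $S^2_{i,\mu}$. By \eqref{e:gu}, the restriction of $g_u$ to $M$ has degree $\delta(u)$, which is (5).

It remains to prove (4). For a simply connected finite complex $Z$ with $H^3(Z)=0$, the differential of the minimal model gives a natural isomorphism
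\[
\operatorname{Hom}(\pi_3(Z),\Q)\cong\ker\big(\Sym^2H^2(Z)\to H^4(Z)\big).
\]
By the choice of the $4$-handles, the maps $(g_u)_*$ have no common kernel on $\pi_3(W)\otimes\Q$. Dually, $\operatorname{Hom}(\pi_3(W),\Q)$ is spanned by the images of $\operatorname{Hom}(\pi_3(N),\Q)$. So the kernel of the cup product of $W$ is the sum of the spaces $(\Sym^2g_u^*)(R)$. By \eqref{e:guH}, this sum is $\widehat R$.
\end{proof}

\subsection{Computing the mapping degree set}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ and $W$ be as in Proposition \ref{cobordism}. By part (5) of that proposition and \eqref{e:A}, we have $A\subseteq D(M,N)$. Since $0\in A$, it remains to show that $\deg(f)\in A$ for every map $f\colon M\to N$ of non-zero degree.

\smallskip
\noindent{\bf Step I.} {\em The map on $H^2$.}
As $(W,M)$ is $(n-4)$-connected, restriction from $W$ to $M$ is bijective on cohomology in degrees $\le n-5$ and injective in degree $n-4$, with integer or rational coefficients. Since $n\ge 8$, it follows that $H^2(M)=V\otimes E$, that $H^3(M)=0$, and that the kernel of $\Sym^2H^2(M)\to H^4(M)$ is $\widehat R$.

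The map $f^*\colon V\to V\otimes E$ is injective because $\deg(f)\ne0$, and its symmetric square sends $R$ into $\widehat R$. By Lemma \ref{tensor},
\[
f^*(y)=Ty\otimes\xi,\qquad\text{where } \xi^2\in E_2,\quad T\in\GL(V),\quad(\Sym^2T)(R)\subseteq R.
\]

\smallskip
\noindent{\bf Step II.} {\em A rational zero of $G$.}
Let $\bx$ be either $\bx'$ or $\bx''$. The tuple $f^*\bx=T\bx\otimes\xi$ is admissible in $M$. By Lemma \ref{massey} (3), it is admissible in $W$. Evaluate its product in $H^n(W)$ on the class $[M]=[Y]$. By naturality and Proposition \ref{cobordism} (2),
\begin{equation}\label{e:main}
\deg(f)\cdot\ms{\bx}[N]=\ms{(\xi_1\varphi_0+\xi_{u_1}\varphi_1)T\bx}[P]+\sum_{i=2}^c\ms{\xi_{u_i}T\bx}[N].
\end{equation}
The left-hand side is non-zero. So the coordinates $\xi_1,\xi_{u_1},\dots,\xi_{u_c}$ do not all vanish. By Lemma \ref{veronese} (1), $\xi$ is a non-zero multiple of $\nu(u)$ for some $u\in\Q^s$ with $G(u)=0$. After rescaling $T$, we may assume that $\xi=\nu(u)$.

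\smallskip
\noindent{\bf Step III.} {\em Two formulas for the degree.}
Now $\xi_1=1$ and $\xi_{u_i}=u_i$, and $u_2,\dots,u_c\in\{0,1\}$. Let $\lambda,t\in\Q^\times$ be associated with $T$ by Proposition \ref{target} (5). In particular $T\bx$ is admissible. By Proposition \ref{family} (2), the right-hand side of \eqref{e:main} equals
\[
(cu_1+u_2+\dots+u_c)\cdot\ms{T\bx}[N]=\delta(u)\cdot\ms{T\bx}[N].
\]
Taking first $\bx=\bx'$ and then $\bx=\bx''$, we obtain
\[
\deg(f)=\delta(u)\,\lambda^2t^{\ell-2}\qquad\text{and}\qquad\deg(f)=\delta(u)\,\lambda^2t^{\ell-1}.
\]
Since $\deg(f)\ne0$, this forces $t=1$. Hence $\deg(f)=\lambda^2\delta(u)$, and $1$, $\lambda$ and $\lambda^{-1}$ are eigenvalues of $T$.

\smallskip
\noindent{\bf Step IV.} {\em Integrality.}
For $y\in V_\Z$, the class $f^*(y)=Ty\otimes\nu(u)$ is integral in $M$, and hence in $W$. By Proposition \ref{cobordism} (3), the endomorphism $\mu(u)T$ maps the lattice $V_\Z$ into itself for every $\mu\in\cM$. So its rational eigenvalues are integers.

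For $\mu=1$ we find that $\lambda$ and $\lambda^{-1}$ are integers, so $\lambda^2=1$. For $\mu=u_i$, the eigenvalue $1$ of $T$ shows that $u_i\in\Z$. Thus $u\in\Sigma$, and
\[
\deg(f)=\delta(u)\in A
\]
by \eqref{e:A}. This proves that $D(M,N)=A$.
\end{proof}

\section{Applications}

\subsection{The optimal dimension}
A simply connected space has {\em positive weights} if its minimal model has a weight grading in which all elements of positive degree lie in positive weights. We use two known results.

\begin{thmx}\label{t:Manin} \cite[Theorem A]{Man1}
Let $Z$ be a simply connected finite complex with positive weights. There is an integer $t_0\ge1$ such that, for every multiple $t$ of $t_0$, some self-map of $Z$ realizes the endomorphism of the minimal model which is multiplication by $t^i$ in weight $i$.
\end{thmx}

\begin{thmx}\label{t:CN} \cite[Theorem 1.2]{CN}
An automorphism of the cohomology algebra of a simply connected $7$-manifold $N$ is induced by a self-equivalence of $N_\Q$ if and only if it commutes with the top component $\mathcal B^8(N)\to H^7(N)$ of the Bianchi--Massey tensor.
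\end{thmx}

Here $\mathcal B^8(N)$ is a natural subspace of $\Sym^2\mathcal E$, where $\mathcal E$ is the kernel of the multiplication map $(H^0(N)\otimes H^4(N))\oplus\Sym^2H^2(N)\to H^4(N)$.

\begin{proof}[Proof of Proposition \ref{low}]
It suffices to show that $N$ has positive weights. Indeed, Theorem \ref{t:Manin} then gives a self-map of degree greater than $1$. Composing its iterates with one map $M\to N$ of non-zero degree gives infinitely many degrees.

If $\dim N\le6$, then $N$ is formal \cite{Mi}, and formal spaces have positive weights \cite[Theorem 12.7]{Su}. Let $\dim N=7$, so that $H^1(N)=H^6(N)=0$. Multiply
\[
H^2(N),\ H^3(N),\ H^4(N),\ H^5(N),\ H^7(N)\qquad\text{by}\qquad 2,\ 2^2,\ 2^2,\ 2^3,\ 2^4
\]
respectively. This defines an algebra automorphism. It acts on $\mathcal E$ by $2^2$, so it acts on both $\mathcal B^8(N)$ and $H^7(N)$ by $2^4$. By Theorem \ref{t:CN}, it is induced by an automorphism $\varphi$ of the minimal model $\mathcal N$ of $N$.

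Let $Q^j$ be the space of indecomposables of degree $j$ of $\mathcal N$, and let $\mathcal N_{<j}$ be the subalgebra generated in degrees less than $j$. There is a $\varphi$-equivariant exact sequence
\[
H^j(N)\longrightarrow Q^j\longrightarrow H^{j+1}(\mathcal N_{<j}).
\]
By induction on $j$, every eigenvalue of $\varphi$ on $Q^j$, and hence on $\mathcal N^{>0}$, has the form $2^i$ with $i\ge1$. Giving weight $i$ to the generalized eigenspace of $2^i$ shows that $N$ has positive weights.
\end{proof}

\subsection{The class of all mapping degree sets}

\begin{proof}[Proof of Corollary \ref{char}]
Clearly (2) implies (1). Theorem \ref{t:LU} and the constant map show that (1) implies (3). Theorem \ref{main} shows that (3) implies (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{extra}]
Let $N$ be as in Theorem \ref{main}. There is a manifold $M$ with $D(M,N)=\{0,1\}$. Composing a map $M\to N$ of degree one with the self-maps of $N$ gives $D(N)=\{0,1\}$. For $M_1$, apply Theorem \ref{main} to $A=\Z$. For $M_2$, apply it to a set containing $0$ which is recursively enumerable but not recursive.
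\end{proof}

\end{document}
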